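# Packing Arborescences and Forests in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an unweighted directed multigraph with $m$ edges and rooted edge connectivity $k$. We compute a $(1+\varepsilon)$-approximate maximum fractional packing of arborescences in $m^{1+o(1)}/\varepsilon^2$ time. We also solve three exact problems in $m^{1+o(1)}$ time, for every $k$:

- finding $k$ edge-disjoint arborescences in an Eulerian digraph;
- finding a smallest rooted $k$-connected spanning subgraph of any digraph;
- partitioning an undirected multigraph into the minimum number of forests.

In general digraphs we find $k$ edge-disjoint arborescences in $m^{3/2+o(1)}$ time. All of these results follow from an almost-linear-time algorithm for splitting off many vertices at once while preserving rooted connectivity exactly.

## 1. Introduction

Graphs are unweighted and may have parallel edges, which are counted in $m$. Fix a root $r$, and write $\rho(Y)$ for the number of edges entering a vertex set $Y$. A digraph is **$k$-connected** if $\rho(Y)\ge k$ for every nonempty $Y\subseteq V-r$. This forces $m\ge k(n-1)$. An *arborescence* is a spanning tree directed away from $r$. Edmonds [Edm73] proved that a digraph is $k$-connected exactly when it has $k$ edge-disjoint arborescences.

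### Previous results

The cut side of Edmonds' theorem is now solved in almost-linear time. Jiang, Long, Saranurak and Wang [JLSW25] gave a polylogarithmic approximation. Quanrud [Qua25] and Mosenzon [Mos25] gave $(1+\varepsilon)$-approximations. Fleischmann, Li, Saranurak and Wang [FLSW26] gave an exact algorithm. We may therefore assume that the largest feasible $k$ is known.

The best bounds on the packing side are weaker.

- **Approximate packing.** [JLSW25] finds $k$ arborescences with congestion $n^{o(1)}$ in $m^{1+o(1)}$ time, assuming a directed expander-routing subroutine. A $(1+\varepsilon)$-approximate fractional packing takes $\tilde O(mk)$ time for fixed $\varepsilon$ [CLN+21]. An almost-linear bound for it is posed as an open problem in [FLSW26].
- **Exact packing.** Gabow [Gab95] takes $\tilde O(mk+k^2n^2)$ time, which can be quadratic in $m$. Bhalgat, Hariharan, Kavitha and Panigrahi [BHKP08] take $\tilde O(mk+nk^4)$ time, and $\tilde O(m+nk^3)$ in bidirected graphs.
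- **Sparse certificates.** A $k$-connected spanning subgraph with $k(n-1)$ edges can be found in $\tilde O(mk)$ time [Gab95].
- **Forest partitions.** Gholami et al. [GHJ+26] find an optimal forest partition of a simple graph in $\min\{n^{2+o(1)},m^{4/3+o(1)}\}$ time. Their almost-linear algorithm for all densities may use one extra forest.

### New results

Our algorithms are randomized and succeed with high probability.

**Theorem 1.** Let $G$ be a $k$-connected digraph.

- **(a)** For $1/m\le\varepsilon\le1$, in $m^{1+o(1)}/\varepsilon^2$ time we can find $Mk$ arborescences that use each edge at most $(1+\varepsilon)M$ times, where $M=O(\varepsilon^{-1}\log m)$. This gives a fractional packing of value $k/(1+\varepsilon)$.
- **(b)** For every integer $z\ge1$, in $m^{1+1/z+o(1)}$ time we can find $k$ arborescences that use each edge at most $z$ times.
- **(c)** If $d^-(v)\ge d^+(v)$ for all $v\ne r$, we can find $k$ edge-disjoint arborescences in $m^{1+o(1)}$ time. This covers Eulerian digraphs and bidirected graphs.
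- **(d)** In general, we can find $k$ edge-disjoint arborescences in time $(m+kn\min\{k,n\})\,m^{o(1)}\le m^{3/2+o(1)}$.

**Theorem 2.** Given a $k$-connected digraph, in $m^{1+o(1)}$ time we can find a $k$-connected spanning subgraph with exactly $k(n-1)$ edges, and a partition of these edges into $k$ undirected spanning trees.

**Theorem 3.** A loopless undirected multigraph can be partitioned into the minimum number of forests in $m^{1+o(1)}$ time.

Theorem 1(a) answers the $(1+\varepsilon)$ question of [FLSW26] for unweighted multigraphs, the setting of the packing theorem in [JLSW25]. We do not obtain almost-linear time for exact packing in all digraphs, or for capacities given in binary.

### Approach

Everything reduces to a splitting theorem, Theorem 4. As in [Gab95], we certify connectivity by undirected spanning trees with prescribed total in-degrees. We add these trees in batches. Each new tree starts as a star of *virtual* edges at the root, and two steps alternate to remove those edges.

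1. A local minimum-cost flow removes a constant fraction of the virtual edges at one vertex (Section 3). This is cheap on average as long as the vertex has many virtual edges.
2. Once the virtual edges are thinly spread, recursive calls with much smaller $k$ concentrate them on half as many vertices (Section 4).

Packing arborescences by splitting off vertices and reinserting them is an established method [BFJ95, BHKP08]. The idea of using depth-dependent flow costs to keep forests acyclic comes from the star insertion procedure of [GHJ+26]. Our exchange step is local and also chooses the splitting. Combining it with concentration removes the dependence on $k$.

### Tools

An optimal integral minimum-cost flow in a network with $s$ arcs and integer data bounded by $\mathrm{poly}(s)$ can be computed in $s^{1+o(1)}$ time [CKL+22, BCK+23]. We also use dynamic trees [ST83] and balanced search trees for sequences, at polylogarithmic cost per operation.

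If $e(Y)$ counts the edges with both ends in $Y$, then

$$\rho(Y)=\sum_{v\in Y}d^-(v)-e(Y).\tag{1}$$

So two orientations of a graph with the same in-degrees have the same cut values.

## 2. The splitting theorem

A **splitting instance** consists of a loopless digraph $G$, a root $r$, an integer $k\ge1$, and a set $S\subseteq V-r$ of *switches*. All other vertices, including $r$, are *terminals*. Edges may enter $r$. We require:

- **(S1)** $\rho(Y)\ge k$ for every $Y\subseteq V-r$ that contains a terminal.
- **(S2)** Every switch $x$ has $d^-(x)=d^+(x)=:d(x)\ge k$. At most $d(x)/2$ of its $2d(x)$ edges join it to other switches.

A **pairing** matches, at each switch, the edges entering it in $G$ with the edges leaving it in $G$. A matched pair is a *passage*. Following passages partitions the edges into trails. We require that every trail run from a terminal to a terminal, possibly the same one. These trails are called **links**. They are the edges of the *link graph*, a digraph on the terminals.

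An initial pairing is easy to find. By (S2), every edge entering a switch from another switch can be matched with an edge going to a terminal.

**Theorem 4.** Given a splitting instance, in $m^{1+o(1)}$ time we can find a pairing whose link graph is $k$-connected. We also obtain $k$ edge-disjoint undirected spanning trees of the link graph that use no link entering $r$.

**Proof of Theorem 2 from Theorem 4.** Delete loops and edges entering $r$. For each $v\ne r$, create a switch $v'$ and redirect all edges entering $v$ to $v'$. Add $k$ edges $v'\to v$ and $d^-(v)-k$ edges $v'\to r$. Condition (S2) holds.

For (S1), let $Y$ contain a terminal. If $v\in Y$ and $v'\notin Y$ for some $v$, then $k$ edges enter $Y$. Otherwise every original edge entering the terminal part of $Y$ also enters $Y$.

Apply Theorem 4. The links not entering $r$ correspond to $k(n-1)$ distinct original edges. They form a $k$-connected graph, and the $k$ trees partition them. ∎

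### Configurations

The algorithm for Theorem 4 maintains a **configuration**, consisting of:

- a pairing;
- undirected spanning trees $T_1,\dots,T_K$ on the terminals, where $K\le k$; their indices are called *colours*;
- a *pool* containing all links that are in no tree, each with a chosen direction.

Each tree edge is either a link or a **virtual edge** $rv$, which is not part of $G$. No link lies in two trees.

Direct each tree away from $r$. Every link, and hence every edge of $G$, now has a current direction, which may differ from its direction in $G$. We maintain the following invariant.

> **(I)** Ignoring virtual edges, every terminal has the same in-degree as in $G$. Every edge that enters $r$ in $G$ still enters $r$.

Switches keep their in-degrees automatically. By (1), condition (S1) therefore holds in the current orientation.

We store links as balanced search trees and the $T_c$ as dynamic trees with adjacency lists. For a set $X$ of terminals, $\operatorname{vol}(X)$ is the sum of their degrees in $G$. If $r\notin X$, then $\operatorname{vol}(X)\ge k|X|$.

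## 3. A local exchange

Fix a terminal $t\ne r$. Let $C$ be the set of colours containing a virtual edge $rt$, and suppose $p=|C|\ge1$. For $c\in C$, let $Z_c$ be the vertex set of the component of $t$ in $T_c-rt$. Put

$$X=\{v: v\in Z_c\text{ for more than }p/2\text{ colours }c\in C\},\qquad q=\lceil p/8\rceil .$$

Then $t\in X$ and $r\notin X$. Terminals not in $X$ are called *outside*.

**Lemma 5.** In expected time $\big(\operatorname{vol}(X)+\sum_{c\in C}|Z_c|\big)m^{o(1)}$, we can obtain a configuration with the same colours in which $t$ has $q$ fewer virtual edges. Every other non-root terminal keeps its number of virtual edges. A colour with no virtual edge acquires none.

The rest of this section proves the lemma. Compute $X$ by traversing the sets $Z_c$. Throughout the proof, **all trees are directed away from $t$**, and virtual edges are treated as one-edge links.

### Step 1: The local part of the graph

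Call a switch $x$ *heavy* if at least $d(x)/4$ of its edges join it to $X$, and *light* otherwise. An edge, real or virtual, is *local* if it meets $X$ or a heavy switch. There are $O(\operatorname{vol}(X))$ local edges.

By (S2), more than $d(x)/4$ of the edges currently entering a light switch $x$ come from outside terminals. If $x$ meets $j\ge1$ local edges, choose $\min\{q,j\}$ of these entering edges and call them *feeders*. Since $q-1<d(x)/8$, random sampling finds each feeder in $O(1)$ expected trials.

**Claim A.** There are $q$ edge-disjoint directed paths from outside terminals to $t$ that use only local edges and feeders. They end in pool links.

*Proof.* Let $t\in Y\subseteq X\cup S$. With the trees rooted at $r$, at least $k+p$ edges enter $Y$, counting virtual edges. Rerooting one tree at $t$ reverses an $r$–$t$ trail, which lowers this number by exactly one. So at least $k+p-K\ge q$ edges now enter $Y$.

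By Menger's theorem there are $q$ edge-disjoint paths from the outside terminals to $t$. Shorten each so that it starts at its last outside terminal or light switch. It then uses only local edges. To each path starting at a light switch, prepend a distinct feeder. Finally, no tree link enters $t$. ∎

A passage is *selected* if it contains a local edge or a feeder. A link *participates* if it contains such an edge. Cut the participating links at their selected passages into *segments*. Every local edge and every feeder is a segment by itself. Links that do not participate are untouched until Step 5.

### Step 2: The flow network

Build a digraph $\Phi$ whose arcs are the segments. Each of its nodes is located at a vertex of $G$.

- There is one node for each selected passage.
- There is a node $(v,c)$ for each $v\in X$ and each colour $c$. All links of colour $c$ that start or end at $v$ do so at this node.
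- Every other start or end of a participating link gets its own *private* node.

A private start at an outside terminal is a *source*. A private end at $t$ is a *sink*.

Every node has at most one entering segment, and $\Phi$ is acyclic. So $\Phi$ is a forest of out-trees. Let $\Lambda=O(\operatorname{vol}(X))$ be its number of nodes.

Give each segment capacity 1 and cost 0. Add a *hub* $h_v$ for each $v\in X-t$ and for each switch $v$ with a selected passage. For every node $\nu$ located at such a vertex $v$, add two uncapacitated arcs:

- $\nu\to h_v$, of cost 1 if $\nu$ is a private end and cost 0 otherwise;
- $h_v\to\nu$, of cost

$$\beta(\nu)=\begin{cases}\Lambda-\operatorname{depth}_\Phi(\nu)&\text{if }v\text{ is a terminal},\\ \Lambda+1&\text{if }v\text{ is a switch}.\end{cases}$$

Join a supersource $\sigma$ to all sources, and all sinks to a supersink, by uncapacitated arcs of cost 0.

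By Claim A, a flow of value $q$ exists. Compute an integral one of minimum cost. Every cycle of the network has positive cost, so this flow is a sum of paths. Hence every node that carries flow has a residual path back to $\sigma$ of cost at most 0. Optimality gives:

> **(★)** The residual network has no closed walk of negative cost. It also has no walk of negative cost from $\sigma$ to a node that carries flow.

**Claim B.** If a source carries no flow, then no segment in its tree of $\Phi$ carries flow.

*Proof.* Otherwise take a topmost such segment, leaving a node $\nu$. Its flow reaches $\nu$ from a hub. Walk from $\sigma$ down to $\nu$ at cost 0, then back to that hub at cost $-\beta(\nu)$. This contradicts (★). ∎

### Step 3: Reversing the flow

Reverse every segment that carries flow. Each segment, in its new direction, is a residual arc of cost 0. We now reassemble the segments into links.

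**At a switch.** Call a passage *positive* if only its entering segment was reversed, and *negative* if only its leaving segment was reversed. Both edges of a positive passage now point away from the switch. Both edges of a negative passage point towards it.

By conservation at the hub, the two kinds are equally numerous. Match them arbitrarily. In each matched pair of passages, exchange the two edges that leave the switch *in $G$*.

Each resulting *new passage* is legal in $G$, and it is consistently directed in the new orientation. Traversing it corresponds to the residual walk

$$\text{negative passage}\to\text{hub}\to\text{positive passage},$$

which has cost $-(\Lambda+1)$. A closed trail avoiding the terminals would contain a new passage, contradicting (★). So we have a pairing again, and every link is consistently directed.

**At a terminal.** Call a node where a participating link used to end a *slot*. Label the slot with that link's colour, or with "pool". A slot is *vacated* if its entering segment was reversed.

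At $v\in X-t$, conservation shows that the vacated slots are as numerous as the reversed segments that now enter $v$. Assign these segments bijectively to the vacated slots. First, whenever possible, give a vacated slot a segment that used to leave that same node. Assign the rest arbitrarily.

Suppose a segment that used to leave $\nu'$ is assigned to a slot $\nu\ne\nu'$. Then $h_v\to\nu'$ and $\nu\to h_v$ both carry flow. So there are residual arcs

$$\nu'\to h_v\ \text{ of cost }-\beta(\nu'),\qquad h_v\to\nu\ \text{ of cost at most }0.\tag{2}$$

A slot that is not vacated keeps its segment. Each reassembled link takes the label of the slot where it now ends. The only exceptions are the $q$ links that now end at used sources. We call these **freed** and leave them unlabelled.

Slots at outside terminals cannot carry flow, so they are never vacated. Consequently:

- every terminal other than $t$ has exactly one entering link of each colour, whose tail we call its *parent* in that colour;
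- $t$ has $q$ fewer entering pool links, and every other terminal has as many as before.

By Claim B, every link in the $\Phi$-tree of an unused source is unchanged, including its direction and label. In particular, every link whose tail is now outside $X$ is unchanged. A virtual edge has no passages and has the outside end $r$, so it is either unchanged or freed.

### Step 4: Every colour is still a tree

Call a link **fresh** if it contains a new passage, or if it now has a colour that it did not have before. A link of colour $c$ that is not fresh belonged to the old tree $T_c$.

**Claim C.** Let $\ell$ be a link with tail $u\in X-t$, and let $c$ be any colour.

1. If $\ell$ is fresh, there is a negative residual walk from $(u,c)$ to a node carrying flow.
2. If $\ell$ has colour $c$ and head $v\in X-t$, there is a residual walk from $(u,c)$ to $(v,c)$ of cost at most 0. Its cost is negative if $\ell$ is fresh.

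*Proof.* If $\ell$ has colour $c$ and is not fresh, its segments form a walk of cost 0 from $(u,c)$ to $(v,c)$.

Suppose $\ell$ contains a new passage. Go from $(u,c)$ through $h_u$ to the first node of $\ell$, at cost at most $\Lambda$, and then follow $\ell$. At its first new passage we reach a hub carrying flow, with negative total cost. All later steps, including (2) if it is needed, have nonpositive cost.

Otherwise $\ell$ is an old link with a new colour. It changed slots, so it was reversed. It used to run from a node $\nu'$ at some $v\in X-t$ down to a node $\nu$ at $u$. By (2), the walk

$$(u,c)\to h_u\to\nu\to\dots\to\nu'\to h_v$$

is residual. Its cost is $\beta(\nu)-\beta(\nu')<0$, because $\nu$ is deeper than $\nu'$. The hub $h_v$ carries flow, and (2) extends the walk to the new slot of $\ell$. ∎

Call $u\in X$ **anchored** if, in every colour, following parents from $u$ reaches $t$ without leaving $X$. In particular, $t$ is anchored.

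**Claim D.** The tail of every fresh link is anchored. So is the tail of every freed link that was previously a pool link.

*Proof.* A directed cycle of one colour contains a fresh link, since the old trees were acyclic. By Claim C(2) and (★), no such cycle lies inside $X-t$.

Suppose $u\in X$ is not anchored. Then in some colour $c$, its chain of parents leaves $X$. The link through which it leaves is unchanged and starts at an unused source. By Claim C(2), there is a residual walk of cost at most 0 from $\sigma$ to $(u,c)$.

A fresh link has its tail in $X$. If this tail were $u$, Claim C(1) would contradict (★).

A freed former pool link also has its tail in $X$. If this tail were $u$, the link's private end $\nu$ would send flow to $h_u$. The residual walk $(u,c)\to h_u\to\nu$ has cost $-1$, which again contradicts (★). ∎

It follows that no colour has a directed cycle anywhere. Such a cycle would contain a fresh link, whose tail has a chain of parents leading to $t$. Thus every colour is a spanning tree rooted at $t$.

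The virtual edges $rt$ are unchanged. From now on, $T_c$ and $Z_c$ refer to the current trees. At this point **every anchored vertex lies in $Z_c$ for every $c\in C$**, because its path to $t$ avoids $r$.

### Step 5: Replacing virtual edges by freed links

Process the freed links one at a time. Each is given a different *target* colour in $C$, which loses its virtual edge $rt$. Apart from the target, processing a link changes only the colour that this link had originally.

Let $e$ be a freed link, ending at a source $s$ located at the outside terminal $a$. Call $c^*\in C$ *eligible* if:

1. $c^*$ is not the old colour of the link at any used source other than $s$;
2. $c^*$ has not yet been a target;
3. $a\notin Z_{c^*}$.

**Claim E.** More than $p/4$ colours are eligible. For each of them, $Z_{c^*}$ contains all anchored vertices.

*Proof.* Conditions 1 and 2 imply that $T_{c^*}$ has not changed since Step 4. This proves the second statement.

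Since $a\notin X$, originally $a\notin Z_c$ for at least $p/2$ colours $c\in C$. Conditions 1 and 2 exclude at most $2(q-1)<p/4$ of them. Let $c$ be one of the rest.

The old $t$–$a$ path in $T_c$ begins with the virtual edge $tr$. Each later participating link on this path lies in a $\Phi$-tree whose root is the source of a link on the same path. That source is not $s$, because the link at $s$ pointed away from $a$. By condition 1, the source is unused. So the whole path is unchanged, and still $a\notin Z_c$. ∎

Sample from $C$ until an eligible colour $c^*$ is found. There are two cases.

**The link $e$ is fresh or was a pool link.** Its tail is anchored, so it has exactly one end in $Z_{c^*}$. Replace $rt$ by $e$ in $T_{c^*}$.

**The link $e$ is an old link of some colour $c$.** By condition 1, applied to the earlier freed links, $c$ has not been a target. So $T_c$ consists of fresh links and old links of colour $c$. The cycle in $T_c+e$ must therefore contain a fresh link, and hence an anchored vertex. It also contains $a$.

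This cycle crosses the boundary of $Z_{c^*}$ at least twice. Choose a crossing link $f$ other than the virtual edge $rt$, and perform

$$T_c\leftarrow T_c+e-f,\qquad T_{c^*}\leftarrow T_{c^*}+f-rt .$$

Both remain spanning trees. The choice $f=e$ is allowed, and it is forced if $c=c^*$.

Dynamic trees find a marked fresh link on the cycle. Binary search along the two arcs of the cycle between its anchored end and $a$ then finds $f$. This takes polylogarithmic time.

### Conclusion of the proof

Root the trees at $r$ again. The in-degree of a terminal $v\ne r$, ignoring virtual edges, is

$$K-\#\{\text{virtual edges at }v\}+\#\{\text{pool links entering }v\}.$$

Both counts fell by $q$ at $t$, and neither changed elsewhere. Edges entering $r$ in $G$ remain in their pool slots. So (I) holds.

Virtual edges changed colour only by moving into colours of $C$. We used one minimum-cost flow on a network of size $O(\operatorname{vol}(X))$, and $\tilde O(\operatorname{vol}(X))$ expected further work after computing $X$. This proves Lemma 5. ∎

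## 4. Eliminating vertices

This section uses Theorem 4 as a subroutine. When Section 5 applies it within the proof of Theorem 4, the calls have a strictly smaller connectivity parameter.

### One round

Let $H$ be $k$-connected and loopless, with no edge entering $r$. Let $U$ be a nonempty set of non-root vertices satisfying $d^+(v)\le\frac32d^-(v)$. A **round on $U$** does the following.

1. Choose $S\subseteq U$ with $|S|\ge|U|/48$ such that each $v\in S$ has at most $d^-(v)/2$ edges to or from $S$.
2. For each $v\in S$ with *surplus* $d^+(v)-d^-(v)>0$, choose that many edges uniformly without replacement among those entering $v$ from outside $S$. Add a **duplicate** of each. Balance the other vertices of $S$ by adding edges to $r$.
3. Apply Theorem 4 with switch set $S$, and then apply Lemma 6 below.
4. Replace $H$ by the link graph, deleting loops and links entering $r$.

To carry out step 1, sample each vertex of $U$ with probability $1/12$. Discard each sampled vertex that has too many edges to other sampled vertices. By Markov's inequality, at least $|U|/24$ vertices remain in expectation. So $O(1)$ trials suffice in expectation.

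Step 2 produces a splitting instance, and the new $H$ is $k$-connected.

The next lemma will let us reinsert the vertices of $S$. Order them as $v_1,v_2,\dots$. A *$j$-trail* is a piece obtained by cutting the links at all visits to $v_1,\dots,v_j$.

**Lemma 6.** In near-linear time we can change the pairing, without changing the link graph, so that each $v_j$ is visited by at least $k$ distinct $(j-1)$-trails.

*Proof.* Process the vertices in order. Suppose fewer than $k$ of the $(j-1)$-trails visit $v=v_j$. Since $d^-(v)\ge k$, one of them visits $v$ twice. Let $Q$ be its closed subtrail between two consecutive visits. There are no loops in $H$, so $Q$ contains a later switch $x$.

At least $k/2$ trails begin with an edge from outside $S$ to $v$. At least $k/2$ other trails begin with an edge from outside $S$ to $x$. So one of the latter does not visit $v$. Cut out $Q$ and splice it into that trail at $x$.

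One more trail now visits $v$. All $(j-1)$-trails keep their first and last edges, so the link graph and the guarantees for earlier vertices are preserved.

To find the receiving trail, scan the edges entering $x$ from outside $S$, never rescanning an edge while processing $v$. Each scanned edge begins a distinct trail that ends up visiting $v$. Processing $v$ therefore takes $\tilde O(d(v))$ time. ∎

### The elimination procedure

Let $H_0$ be $k$-connected and loopless, with no edge entering $r$ and in-degree exactly $k$ at every other vertex. Rounds preserve these properties: terminal in-degrees do not increase, and connectivity prevents them from falling.

Fix $\gamma\le1/16$. Before each round, the caller may declare some vertices *protected*. Let $N$ be the current number of non-root vertices, and let $P$ be the set of those with out-degree at most $k$. Repeat the following.

- If $N=0$, or more than $\gamma N$ vertices are protected, stop.
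- Otherwise, if $|P|\ge2\gamma N$, run a round on the unprotected vertices of $P$. It creates no duplicates.
- Otherwise, run a *duplicating round* on the unprotected vertices of out-degree at most $(1+8\gamma)k$.

The out-degrees of non-root vertices sum to at most $kN$. In the last case, the total surplus is therefore at most $k|P|<2\gamma kN$. At most $N/4$ vertices have surplus above $8\gamma k$, so the round runs on at least $N/2$ vertices.

Thus there are $O(\min\{n,\gamma^{-1}\log n\})$ rounds. At most $R=O(\log n)$ of them are duplicating rounds, where the bound $R$ does not depend on $\gamma$.

Every edge of the current graph represents a walk in $H_0$. A duplicate represents the same walk as its original. For a set $F$ of edges of $H_0$, let $D_F$ be the total number of duplicates created whose walks meet $F$. Splitting only concatenates or discards walks. Hence, at all times,

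$$\text{at most }|F|+D_F\text{ current edges have walks meeting }F.\tag{3}$$

**Lemma 7.** For every integer $z\ge1$,

$$\Pr[D_F\ge z]\le\left(\frac{16e\gamma R\,(|F|+z)}{z}\right)^{z}.$$

*Proof.* At the start of each duplicating round, list the edges whose walks meet $F$. Until $z$ such duplicates have been created, each list has fewer than $|F|+z$ entries. So if $D_F\ge z$, there are $z$ pairs (round, list position), among $R(|F|+z)$ possibilities, whose edges are all duplicated.

Each vertex duplicates at most $8\gamma k$ of at least $k/2$ candidate edges. Conditional on the past and on $S$, any $j$ specified edges are therefore all duplicated in one round with probability at most $(16\gamma)^j$. A union bound gives $\binom{R(|F|+z)}{z}(16\gamma)^z$, which is at most the stated bound. ∎

In particular, for $0<\varepsilon\le1$, $|F|=M$ and $\gamma=\varepsilon/(64eR)$, taking $z=\lceil\varepsilon M\rceil$ gives

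$$\Pr[D_F\ge\varepsilon M]\le2^{-\varepsilon M}.\tag{4}$$

### Concentrating virtual edges

**Lemma 8.** Let $J$ be a union of $g$ edge-disjoint arborescences. Suppose $\Delta$ of its edges, all leaving $r$, are virtual and the others are real. Let $0<\delta\le1/6$, $\gamma=\delta/(64eR)$, and let $M$ be a positive integer.

One run of the elimination procedure with connectivity parameter $Mg$ finds a set $A\subseteq V-r$ such that, except with probability $|E(J)|\,2^{-\delta M}$:

1. $|A|\le 2\Delta/(\delta\gamma g)$;
2. every nonempty $Y\subseteq V\setminus(A\cup\{r\})$ is entered by at least $(1-3\delta)g$ real edges of $J$.

*Proof.* Form $H_0$ by taking $M$ copies of each edge of $J$. Call a current edge virtual if its walk starts with a virtual edge. All other walks contain only real edges. Protect a vertex when more than $\delta Mg$ virtual edges enter it. Let $A$ be the set of non-root vertices left when the procedure stops.

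By (3) and (4), we may assume that each edge of $J$ always lies on at most $(1+\delta)M$ current walks. Then there are at most $2M\Delta$ virtual edges, and at most $2\Delta/(\delta g)$ protected vertices. The stopping rule gives statement 1.

For statement 2, consider the round that eliminates the last vertices of $Y$. Call these vertices $Y'$. They lie in $S$ and are unprotected.

If $|Y'|=1$, at least $(1-\delta)Mg$ real edges enter $Y'$ at the start of the round. If $|Y'|\ge2$, each vertex of $Y'$ receives at least $(\frac12-\delta)Mg$ real edges from outside $S$. In both cases, at least $(1-2\delta)Mg$ real walks start outside $Y$ and end in $Y$.

Each such walk contains a real edge of $J$ entering $Y$. The number of these edges is therefore at least $(1-2\delta)g/(1+\delta)\ge(1-3\delta)g$. ∎

## 5. Proof of Theorem 4

Let $m_0$ be the number of edges in the top-level instance, and let $L=\lceil\log_2m_0\rceil+1$. All recursive calls use the bound $R=100L$ and the parameters

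$$\delta=\frac1{6L},\quad\gamma=\frac{\delta}{64eR},\quad\theta=\frac{\delta\gamma}4,\quad M=\Big\lceil\frac{10L}{\delta}\Big\rceil,\quad b=10M\,2^{\lceil\sqrt L\rceil}.$$

Consider a call with $m$ edges and $n$ non-root terminals. Then $kn\le m$. If $n=0$, return the initial pairing.

### The algorithm

Start with the initial pairing and no trees. Put every link in the pool, directed as in $G$.

Suppose $k'<k$ colours are *finished*; these contain no virtual edges. Begin a **batch** by adding

$$g=\max\{1,\lfloor(k-k')/b\rfloor\}$$

*working* colours, each a star of virtual edges. Let $A$ be the set of all non-root terminals.

The batch proceeds in **phases**. At the start of a phase, the virtual edges are exactly one edge $rt$ for each $t\in A$ in each of the $g$ working colours. A phase has three steps.

1. **Reduce.** Call $t\in A$ *active* if it has more than $\theta g$ virtual edges. While active vertices exist, apply Lemma 5 to a uniformly random one. If no virtual edge remains, end the batch.
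2. **Concentrate.** Let $J$ be the union of the working trees, directed away from $r$, with each link regarded as a single edge. It has at most $\theta g|A|$ virtual edges. Lemma 8 gives a set $A'$ with $|A'|\le|A|/2$.
3. **Rebuild.** Put $g'=\lceil(1-3\delta)g\rceil$. Form $J'$ from the real edges of $J$ whose heads are not in $A'$, together with $g'$ virtual edges from $r$ to each vertex of $A'$. By Lemma 8, $J'$ is $g'$-connected. Apply Theorem 2 recursively and take its $g'$ trees as the working colours. Return the other real links of $J$ to the pool, directed as in $J$. Set $g\leftarrow g'$ and $A\leftarrow A'$.

When the batch ends, its working colours become finished.

### Correctness

Step 1 preserves (I) and keeps finished colours free of virtual edges, by Lemma 5.

In step 3, the subgraph returned by Theorem 2 has in-degree $g'$ at every non-root terminal. It therefore contains all the new virtual edges. Directing its trees away from $r$ preserves these in-degrees and the directions of the virtual edges. So (I) holds, as does the condition required at the start of a phase.

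The set $A$ halves in each phase, so it is empty after at most $L$ phases. Since $(1-3\delta)^L\ge1/2$, a batch finishes at least half the colours it started with. There are thus $O(bL)$ batches, and their initial sizes sum to at most $2k$.

At the end, the link graph in its current orientation contains $k$ edge-disjoint arborescences. By (I) and (1), it is also $k$-connected when its links are directed as in $G$. By (I), no tree uses a link that enters $r$ in $G$.

### The cost of one Reduce step

Suppose $N$ vertices are active. For a fixed colour $c$, the sets $Z_c$ belonging to different vertices $t$ are disjoint, since they are subtrees of different children of $r$. Hence a uniformly random active vertex satisfies

$$\mathbb E\sum_{c\in C}\operatorname{vol}(Z_c)\le\frac{2gm}{N}.$$

By the definition of $X$, and since $p>\theta g$ and $g\le k$,

$$\operatorname{vol}(X)\le\frac{2}{\theta g}\sum_{c\in C}\operatorname{vol}(Z_c),\qquad\sum_{c\in C}|Z_c|\le\frac1g\sum_{c\in C}\operatorname{vol}(Z_c).$$

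The next exchange therefore takes expected time $\frac{m}{\theta N}\,m_0^{o(1)}$.

Each vertex undergoes $O(L)$ exchanges, and an inactive vertex never becomes active again during the step. So only $O(2^iL)$ exchanges occur while $2^i\le N<2^{i+1}$. Summing over $i$, the step takes expected time $m\cdot m_0^{o(1)}$.

### The recursion

A call has $O(bL^2)=m_0^{o(1)}$ phases. Its expected time, excluding recursive calls, is therefore $m\cdot m_0^{o(1)}$.

If a batch starts with $g=1$, its first Reduce step removes every virtual edge, because $\theta<1$. Such a batch makes no recursive calls.

Otherwise $g\le k/b$. Each phase then makes $L^{O(1)}$ calls to Theorem 4. Each of these has at most $3Mgn\le m$ edges and connectivity parameter at most

$$Mg\le k/2^{\sqrt L}.$$

The recursion thus has depth $O(\sqrt L)$. Since batch sizes sum to at most $2k$, the children of a call have total size $L^{O(1)}kn\le L^{O(1)}m$. The total size of all calls is

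$$m_0\,L^{O(\sqrt L)}=m_0^{1+o(1)},$$

and the expected running time has the same form.

Each use of Lemma 8 fails with probability at most $m_0^{-9}$, so a union bound covers all uses. A final configuration can be checked in near-linear time. We abort a run that fails or exceeds a constant multiple of the expected time bound, and repeat $O(\log m_0)$ times. This proves Theorem 4, and with it Theorem 2. ∎

## 6. Packing arborescences and forests

### Reinserting vertices

Suppose a sequence of rounds reduces $H_0$ to the single vertex $r$. Start with $k$ trivial arborescences and undo the rounds in reverse order. For each colour, maintain a linear order of the vertices present in which parents precede children.

To undo a round, insert its vertices $v_1,v_2,\dots$ in that order. Just before $v=v_j$ is inserted, the edges of the arborescences are $(j-1)$-trails. A trail from $u$ to $w$ that visits $v$ has a *first piece* $u\to v$ and a *last piece* $v\to w$. By Lemma 6, there are at least $k$ first pieces.

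- Suppose colour $c$ uses some trails that visit $v$. Replace each by its last piece. Among their first pieces, add only one whose tail is earliest in the order for $c$.
- Then give each remaining colour a distinct first piece that no colour is using. There are enough, because each colour takes only one.

In either case, place $v$ immediately after its parent in that colour's order. All children of $v$ come later, so each colour remains an arborescence. Once all of $S$ has been inserted, replace each use of a duplicate by a use of its original.

**Lemma 9.** If $F$ is a set of parallel edges of $H_0$, the final arborescences use edges of $F$ at most $|F|+D_F$ times in total. In particular, they are edge-disjoint if no duplicate was created.

*Proof.* Classify each use of an edge or trail by a colour as either *primary* or *charged to a duplicate*. We maintain that each edge or trail has at most one primary use.

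Pieces inherit the status of the use they came from. A use of a previously unused first piece is primary. When a duplicate is replaced by its original, its primary use, if any, becomes charged to that duplicate. Its other uses keep their charges.

All uses charged to one duplicate have the same colour and lie along that duplicate's walk. An arborescence contains at most one edge of $F$. So $F$ has at most $|F|$ primary uses and at most $D_F$ charged uses. ∎

The same charging shows that, if $D_{\{e\}}<z$ for every edge $e$ of $H_0$, then no trail is ever used by more than $z$ colours. Inserting $v$ then takes $\tilde O(z\,d(v))$ time. Below we always have $z=O(\log m)$, so elimination dominates the running time.

### Proof of Theorem 1

**(c)** Delete loops and edges entering $r$. Repeatedly run a round on the set of all non-root vertices. The condition $d^-(v)\ge d^+(v)$ is preserved, so no duplicates are created. The number of edges does not increase from one round to the next. After $O(\log n)$ rounds only $r$ remains. Apply Lemma 9.

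For the other parts, first apply Theorem 2 so that every non-root in-degree is $k$. Then use the elimination procedure with no protected vertices.

**(a)** Replace each edge by a set $F$ of $M=\lceil10\varepsilon^{-1}\log_2(2m)\rceil$ copies. Run the procedure with connectivity $Mk$ and $\gamma=\varepsilon/(64eR)$. By (4), with high probability every such set has $D_F<\varepsilon M$. Lemma 9 gives the required packing.

There are $O(\varepsilon^{-1}\log^2m)$ rounds, each taking $(Mm)^{1+o(1)}$ time. Since $\varepsilon\ge1/m$, the total is $m^{1+o(1)}/\varepsilon^2$.

**(b)** We may assume $z\le\lceil\log_2(2m)\rceil$. Take $\gamma=(2m)^{-1/z}/(32eR)$. By Lemma 7, each single edge $f$ has $D_{\{f\}}\ge z$ with probability at most $1/(2m)$. By Lemma 9, the congestion is therefore at most $z$ with probability at least $1/2$. There are $\tilde O(m^{1/z})$ rounds. Check the output and repeat $O(\log m)$ times.

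**(d)** Take $\gamma=1/(16k)$. Then $8\gamma k<1$, so no eliminated vertex has positive surplus and no duplicate is created. There are $O(\min\{n,k\log n\})$ rounds, each on $O(kn)$ edges. Finally, $\min\{k,n\}\le\sqrt{kn}=O(\sqrt m)$. ∎

### Proof of Theorem 3

We use the standard reduction to rooted connectivity, with the peeling step used in [GHJ+26]. Binary search on the number $k$ of forests, checking each proposed output. It suffices to succeed whenever a partition into $k$ forests exists.

Repeatedly remove a vertex of degree at most $k$. Such vertices can later be restored in reverse order by putting their edges in distinct forests. If $n'$ vertices remain, then $kn'\le2m$.

The remaining graph is a union of $k$ forests, so it has an orientation with all in-degrees at most $k$. One maximum flow finds such an orientation. Add a root $r$ with $k-d^-(v)$ edges to each vertex $v$. The resulting digraph has $kn'\le 2m$ edges.

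Every nonempty set $Y$ of original vertices spans at most $k(|Y|-1)$ edges. So (1) gives

$$\rho(Y)=k|Y|-e(Y)\ge k.$$

Theorem 2 now partitions all $kn'$ edges into $k$ spanning trees. Deleting $r$ leaves the required $k$ forests. ∎
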